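# On the soft modes of elastic interfaces at the depinning transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the bottom of the spectrum of the Hessian of an elastic interface pulled quasistatically through a smooth Gaussian random medium. In every dimension, for every strength of the disorder, and uniformly up to the depinning transition, we prove that the integrated density of states is of order $\lambda^2$, that instabilities occur at a rate proportional to the volume, and that the marginal mode at an instability is exponentially localized. For nearest-neighbour elasticity, this confirms predictions of Cao, Bouzat, Kolton and Rosso. We also obtain Anderson localization in a fixed interval at the bottom of the spectrum.

**MSC classes:** 82C44 · 82B44 · 60K37 · 47B80

**Keywords:** depinning, Middleton states, density of states, localization.

## 1 Introduction

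Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$, with $L\ge3$ and graph distance $|x-y|$, and let $A=-\Delta+m^2$, where $\Delta$ is the nearest-neighbour Laplacian. An interface $u\in\mathbb R^\Lambda$ pulled through a random medium by a spring of stiffness $m^2$ obeys the quenched Edwards–Wilkinson equation
$$\dot u_x=-(Au)_x+F_x(u_x)+f. \tag{1}$$
Here the $F_x$ are independent stationary random functions and $f/m^2$ is the position of the spring. When $f$ is slowly increased from $-\infty$, the interface follows the *least* stationary solution $u(f)$ of (1), called the Middleton state [16]. It advances smoothly except at certain instabilities, where an avalanche starts. The depinning transition is the limit $L\to\infty$, $m\to0$ (see [20]). We always assume
$$L^{-d}\le m\le 1, \tag{2}$$
which includes the critical scaling $m=1/L$.

Small deformations of the interface are governed by the Hessian, or dynamical matrix,
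$$H(f)=A-\operatorname{diag}\big(F_x'(u_x(f))\big). \tag{3}$$
Its low modes have been studied since the early 90s. For charge density waves, Middleton and Fisher [17] found numerically that they stay localized at threshold. In 2018 Cao, Bouzat, Kolton and Rosso [7] simulated (1) with $d=1$ and $m=1/L$, and found a density of states
$$\rho(\lambda)\sim c\lambda,\qquad\lambda\to0, \tag{4}$$
instead of a Lifshitz tail. They predicted that (4) holds in all dimensions. They also predicted that the zero mode at an instability, the epicenter of the avalanche, is localized in all finite dimensions. They describe the case of weak disorder above dimension four as controversial, since in the fully connected model the zero mode can be extended. Their argument for (4) takes as input the "absence of a pseudogap" [18], namely that instabilities are separated by force increments of order $L^{-d}$.

For one degree of freedom, (4) comes from a Jacobian computation, and the exponent changes to $3/2$ if one selects the global minimum [14]. For extended systems, the ground state Hessian has been computed by replicas when the number of components tends to infinity [11]. Rigorous work concerns the annealed complexity in that limit [5], and the existence of pinned and moving phases (see for instance [6, 9]). The difficulty with (3) is that its potential is sampled by a critical interface, so that the theory of the Anderson model does not apply directly. To our knowledge, none of the above predictions had been proved in any dimension $d\ge1$.

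We prove, for all $d\ge1$ and arbitrarily weak disorder,

- (i) the linear tail (4), in integrated form;
- (ii) the absence of a pseudogap, as a two-sided bound on the rate of instabilities;
- (iii) the exponential localization of the epicenters.

The $F_x$ are independent copies of a centered stationary Gaussian process whose spectral density $S$ satisfies
$$\int(1+k^8)S(k)\,dk<\infty,\qquad S(k)\ge c_0k^2\ \text{ near }k=0,\ \text{ for some }c_0>0. \tag{5}$$
Such a process is ergodic, and its paths are $C^3$ and $o(|s|)$ at infinity. Condition (5) allows both random-field disorder, such as the covariance $e^{-s^2}$, and random-bond disorder, such as the derivative of that process. It is preserved when $F$ is multiplied by a positive constant. **Throughout, $c,C>0$ depend only on $d$ and $S$, and never on $L$ or $m$.**

### 1.1 The density of states

Let $N_{L,m}(\lambda)$ be the expected number of eigenvalues of $H(f)$ in $[0,\lambda]$, divided by $L^d$. It does not depend on $f$.

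**Theorem 1.** *Under (2) and (5),*
$$c\lambda^2\le N_{L,m}(\lambda)\le C\lambda^2\qquad\text{for }0<\lambda\le1 .$$
*If $dN$ is any weak limit of the measures $dN_{L,m}$, then there is $\kappa\in(0,\infty)$ such that*
$$N(\lambda)=(\kappa+o(1))\lambda^2\qquad\text{as }\lambda\to0 .$$

These measures form a tight family, by (13) below. In terms of the frequency $\sqrt\lambda$, the theorem is the integrated form of a cubic law for the vibrational density of states.

### 1.2 The epicenters of avalanches

Call $f$ an *instability* if $\det H(f)=0$. The kernel of $H(f)$ is then spanned by a positive unit vector $\psi$.

**Theorem 2.** *Under (2) and (5), the instabilities almost surely form a locally finite set, and the following hold.*

*(i) The expected number of instabilities in $(0,1]$ lies between $cL^d$ and $CL^d$.*

*(ii) Let $K\ge1$. Apart from exceptions whose expected number is at most $CK^{-1/2}L^d$, every instability in $(0,1]$ satisfies*
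$$\psi_y\le Ke^{-c|x-y|}\psi_x\qquad\text{for all }y\in\Lambda,$$
*where $x$ is any maximum point of $\psi$.*

In particular, for the disorder (5) there is no weak-disorder phase with extended epicenters in any finite dimension.

### 1.3 Techniques

The first ingredient is an exact formula for the disorder seen from the interface. Write $F(v)=(F_x(v_x))_x$ and $\tau_vF=(F_x(v_x+\cdot))_x$, and let $\mathbb P$ be the law of $F$. Inequalities are componentwise for vectors, and in the sense of quadratic forms for matrices. Let $\mathcal R$ be the set of $F$ for which no $w\le0$, $w\ne0$, satisfies $Aw\ge F(w)-F(0)$.

**Theorem 3.** *For every $f$, the law of $\tau_{u(f)}F$ is*
$$\mathbb Q=\frac{\det\big(A-\operatorname{diag}F_x'(0)\big)}{\det A}\,1_{\mathcal R}\ \mathbb P. \tag{6}$$

This combines a Kac–Rice computation, used in [12] to count all equilibria, with the statistical tilt symmetry [19]. The normalization is a smooth analogue of the fact that the recurrent states of a sandpile are counted by a determinant [8, 13].

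Applying (6) to the complement of a path bounds the mean Green function by a sum over loop-erased walks, with a factor $\theta<1$ for each site visited. This leads to the following estimate.

**Theorem 4.** *The Green function $G=H(f)^{-1}$ satisfies, for all $x,y$ and $t>0$,*
$$\mathbb E\,G_{xy}\le Ce^{-c|x-y|},\qquad \mathbb P(G_{xy}\ge t)\le Ct^{-2}e^{-c|x-y|}.$$

Thus the linear response $\partial_fu_x=\sum_yG_{xy}$ has bounded mean at the transition, although the law of $u_x(f)$ moves at speed $m^{-2}$.

The second ingredient is that the Hessian at a least solution can degenerate in one direction only. After the nondegenerate directions are split off, a single effective stiffness $\xi_x$ remains. By (6), its conditional density carries a factor $\xi_x$, which is the source of the exponent in Theorem 1. The lower bound there follows from Theorem 2(i) and a monotonicity property of $\mathcal R$.

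### 1.4 Complementary results

The same estimates localize all the low modes. Let $\psi_j$ be orthonormal eigenvectors of $H(f)$, with eigenvalues $\lambda_j$.

**Theorem 5.** *There is $\lambda_0>0$, depending only on $d$ and $S$, such that*
$$\mathbb E\sum_{\lambda_j\le\lambda_0}|\psi_j(x)\psi_j(y)|\le Ce^{-c|x-y|}.$$

**Remark 6.** We do not prove that the limit in Theorem 1 is unique, and our constants are too crude to identify the localization length with the Larkin length. Periodic disorder and long-range elasticity, also discussed in [7], are not covered.

## 2 Pinned configurations

### 2.1 Least solutions

For $D\subset\Lambda$, we denote by $M_D$ the principal submatrix of a matrix $M$. Let $\Psi(v)=A_Dv-F(v)$ on $\mathbb R^D$, and allow a non-uniform force $h\in\mathbb R^D$. The following facts are essentially contained in [16].

**Lemma 7.** *The set $\{v:\Psi(v)\ge h\}$ has a least element $u(h)$, and $\Psi(u(h))=h$. Moreover:*

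*(i) $u$ is nondecreasing, and $u(h_k)\to u(h)$ if $h_k\uparrow h$;*

*(ii) the Jacobian matrix $H(h)$ of $\Psi$ at $u(h)$ is positive semidefinite;*

*(iii) if $H(h)>0$ and $e\ge0$, then $t\mapsto u(h+te)$ is $C^1$ near $0$, with derivative $H^{-1}e$.*

*Proof.* Since $F$ is sublinear, the set contains all large constant vectors. It is bounded below, because at a negative minimum of $v$ we have $m^2v_x\ge F_x(v_x)+h_x$. Let $u$ be its componentwise infimum. Every $v$ in the set satisfies
$$A_{xx}v_x-F_x(v_x)\ge h_x+\sum_{y\sim x,\,y\in D}u_y,$$
and letting $v_x\to u_x$ gives $\Psi(u)\ge h$. If the inequality were strict at $x$, we could lower $u_x$.

Monotonicity is clear. The limit of $u(h_k)$ is a solution lying below $u(h)$, which proves (i).

If $H(h)$ had a negative eigenvalue, it would have a corresponding eigenvector $\psi$ that is positive on one component of $D$ and zero elsewhere. Then $\Psi(u-t\psi)\ge h$ for small $t>0$, a contradiction.

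For (iii), let $v(t)$ be the branch of solutions given by the inverse function theorem. For $t>0$ we have $u(h)\le u(h+te)\le v(t)$. With (i), this gives continuity at $t=0$, so $u(h+te)=v(t)$ near $0$. ∎

### 2.2 The effective stiffness

Let $H\ge0$ be a matrix on $\Lambda$ with the same off-diagonal entries as $A$. By the Perron–Frobenius theorem, its kernel is trivial or spanned by a positive vector. Hence $H_D>0$ for $D\neq\Lambda$. We set $G^D=(H_D)^{-1}$, extended by zero, and $G=G^\Lambda$ if $H>0$. The entries of $G^D$ are nonnegative, and $G^D$ increases with $D$, both entrywise and as a quadratic form.

With $(e_x)$ the standard basis, define
$$\phi^x=e_x+G^{\Lambda\setminus x}\sum_{z\sim x}e_z,\qquad \xi_x=\min_{v_x=1}v\cdot Hv=\frac{\det H}{\det H_{\Lambda\setminus x}} .$$
The minimum is attained at $\phi^x$, and $H\phi^x=\xi_xe_x$. Neither $\phi^x$ nor $\xi_x-H_{xx}$ depends on $H_{xx}$. If $H$ is singular, then $\phi^x=\psi/\psi_x$. Otherwise Schur's formula gives
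$$G=\xi_x^{-1}\phi^x\otimes\phi^x+G^{\Lambda\setminus x},\qquad \xi_x=\frac1{G_{xx}}\le H_{xx},\qquad\phi^x_y=\frac{G_{xy}}{G_{xx}}. \tag{7}$$
We also use the classical expansion over self-avoiding paths $\gamma$ in $D$, identified with their vertex sets:
$$G^D_{xy}=\sum_{\gamma:x\to y}\frac{\det H_{D\setminus\gamma}}{\det H_D}=\sum_{\gamma:x\to y}\det (G^D)_\gamma . \tag{8}$$
It follows from Cramer's rule and Jacobi's identity. For $H=A$ its terms are the weights of loop-erased random walk [15, Chapter 9].

### 2.3 Proof of Theorem 3

We work in any $D$, and define $\mathcal R_D$ like $\mathcal R$ with $A_D$ in place of $A$. If $b=A_D^{-1}h$, then
$$u(h+h';F)=b+u(h';\tau_bF).$$
Since $\tau_b$ preserves $\mathbb P$, *the process $h\mapsto\tau_{u(h)}F$ is stationary.*

By definition, $v=u(\Psi(v))$ if and only if $\tau_vF\in\mathcal R_D$. Write $H_D=A_D-\operatorname{diag}F_x'(0)$, which is positive semidefinite on $\mathcal R_D$ by Lemma 7(ii). For a probability density $q$ on $\mathbb R^D$ and a measurable functional $X\ge0$, the area formula gives
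$$\int q(h)X(\tau_{u(h)}F)\,dh=\int q\big(A_Dv-F(v)\big)\,\big(X1_{\mathcal R_D}\det H_D\big)(\tau_vF)\,dv .$$
Take expectations. The left side becomes $\mathbb EX(\tau_{u(0)}F)$. On the right we replace $\tau_vF$ by $F$, and use $\int q(A_Dv-F(0))\,dv=1/\det A_D$. This proves (6). ∎

Taking $X=1$, we have also shown that
$$\mathbb E[\det H_D;\mathcal R_D]=\det A_D\qquad\text{for every }D\subset\Lambda. \tag{9}$$

From now on $\mathbb Q[X]$ denotes expectation under $\mathbb Q$, and under $\mathbb Q$ the Hessian is $H=A-\operatorname{diag}F'_x(0)$. The measure $\mathbb Q$ is invariant under translations of $\Lambda$. Since $\mathbb Q\ll\mathbb P$, almost surely $H>0$, its spectrum is simple, and any given real number is not an eigenvalue of any $H_D$.

## 3 Technical lemmas

We begin with the a priori bound of Aizenman and Molchanov.

**Lemma 8** ([1], see also [3, Chapter 8]). *Let $M$ be an almost surely invertible real symmetric matrix. Suppose that its diagonal entries at the one or two sites $x,y$ are independent, with densities bounded by $b$, and that all other entries are fixed. Then $\mathbb E|(M^{-1})_{xy}|^{1/2}\le C\sqrt b$, with $C$ absolute.*

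Set $a=2d+1\ge A_{xx}$. For a functional $g\ge0$ of one path, let
$$\theta_g=\mathbb E[g(F_0);F_0'(0)\le a],\qquad\theta=\mathbb P(F_0'(0)\le a)<1 .$$

**Lemma 9.** *For every $\gamma\subset\Lambda$,*
$$\mathbb Q\Big[\det G_\gamma\prod_{x\in\gamma}g(F_x)\Big]\le\theta_g^{|\gamma|}\det(A^{-1})_\gamma .$$

*Proof.* We have $\mathcal R\subset\mathcal R_D$ for all $D$. Indeed, if $w\le0$ violates $\mathcal R_D$, its extension by zero has $(Aw)_y\ge0$ for $y\notin D$, and so violates $\mathcal R$. On $\mathcal R$ we also have $H_{xx}\geq 0$, hence $F_x'(0)\le a$.

Since $\det G_\gamma\det H=\det H_{\Lambda\setminus\gamma}$, formula (6) and independence bound the left side by
$$\theta_g^{|\gamma|}\,\mathbb E[\det H_{\Lambda\setminus\gamma};\mathcal R_{\Lambda\setminus\gamma}]/\det A .$$
Now apply (9) and Jacobi's identity. ∎

The entry $(A^{-1})_{00}$ need not stay bounded as $m\to0$, so Lemma 9 is not yet uniform. To remove this factor, set
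$$\omega(\gamma)=\det(A^{-1})_\gamma/(A^{-1})_{00}.$$
Let $\zeta$ be a Gaussian vector with covariance $A^{-1}$. For any $x\in\gamma$, $\omega(\gamma)$ is the determinant of the covariance of $\zeta_{\gamma\setminus x}$ given $\zeta_x$. It is therefore a product of successive conditional variances, and further conditioning decreases each of them. For disjoint sets $\gamma_i\ni x_i$ this gives the first inequality in
$$\omega\Big(\bigcup_i\gamma_i\Big)\le\omega(\{x_i\}_i)\prod_i\omega(\gamma_i),\qquad\sum_{\gamma:x\to y}\omega(\gamma)=\frac{(A^{-1})_{xy}}{(A^{-1})_{00}}\le1 , \tag{10}$$
and the second is (8).

Next, $\operatorname{Var}(\zeta_x-\zeta_y)=\sup_v(v_x-v_y)^2/(v\cdot Av)\le|x-y|$. Suppose that a set $J$ lies on a walk of length $\ell$. Ordering $J$ along the walk and using $t\le re^{t/r}$, we get
$$\omega(J)\le r^{|J|}e^{\ell/r}\qquad\text{for every }r\ge1 . \tag{11}$$

Finally, if the sets $D_i\supset\gamma_i$ are at mutual distance at least $2$, then $H_{\cup D_i}$ is block diagonal, so
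$$\prod_i\det(G^{D_i})_{\gamma_i}=\det(G^{\cup D_i})_{\cup\gamma_i}\le\det G_{\cup\gamma_i}. \tag{12}$$

**Lemma 10.** *Let $D$ be contained in the ball $B(x,\ell)$, with $\ell\ge1$. Let $\Gamma$ be a finite family of subsets of $D$ containing $x$, repetitions being allowed. Set*
$$X=\sum_{\gamma\in\Gamma}\det(G^D)_\gamma\prod_{y\in\gamma}g(F_y),\qquad\varepsilon=\sum_{\gamma\in\Gamma}\theta_g^{|\gamma|}\omega(\gamma).$$
*Then $\mathbb Q(X\ge t)\le C\ell^d(\varepsilon/t)^{1/2}$ for $t>0$, and consequently $\mathbb Q[X^{1/4}]\le C\ell^d\varepsilon^{1/4}$.*

*Proof.* Let $T\subset\Lambda$ be a maximal set of points at mutual distance at least $2\ell+2$. Then $|T|\ge cL^d/\ell^d$. For $z\in T$, let $X_z$ be the translate of $X$ centered at $z$. By (12), Lemma 9 and (10),
$$\mathbb Q\Big[\prod_{z\in I}X_z\Big]\le\varepsilon^{|I|}\det(A^{-1})_I\qquad\text{for }I\subset T .$$
With $s=\varepsilon/t$, Jensen's inequality and the expansion in principal minors give
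$$|T|\,\mathbb Q[\log(1+X/t)]\le\log\mathbb Q\Big[\prod_{z\in T}(1+X_z/t)\Big]\le\log\det(1+sA^{-1}).$$

The eigenvalues of $A$ are indexed by integer vectors $k$ with $|k|_\infty\le L/2$, and are at least $m^2+|k|_\infty^2/L^2$. Therefore
$$\log\det(1+sA^{-1})\le\log\Big(1+\frac s{m^2}\Big)+CL^{d-1}\sum_{j\ge1}\log\Big(1+\frac{sL^2}{j^2}\Big)\le\frac{\sqrt s}m+CL^d\sqrt s .$$
By (2) this is at most $CL^d\sqrt s$. Markov's inequality gives the tail bound, and integrating it gives the moment bound. ∎

A useful special case is $D=J$ and $\Gamma=\{J\}$, with $g$ replaced by $(a-F'(0))^+g$. Hadamard's inequality $\det H_J\le\prod_JH_{yy}$ then gives $X\ge\prod_Jg(F_y)$. For $J=\{x\}$ and $g=1_{\mathcal E}$, the Cauchy–Schwarz inequality yields
$$\mathbb Q(F_x\in\mathcal E)\le C\,\mathbb P(F_x\in\mathcal E)^{1/4}. \tag{13}$$
In particular, any fixed Gaussian functional of $F_x$ has uniformly bounded moments of all orders under $\mathbb Q$.

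We now isolate a coordinate of the disorder that stiffens one site without moving the interface. Let
$$\eta(s)=-s\Big(\frac{\sin\alpha s}{\alpha s}\Big)^4 .$$
Its Fourier transform is odd, Lipschitz and supported in $[-4\alpha,4\alpha]$. For small $\alpha$, (5) gives $\int|\hat\eta|^2/S<\infty$, so $\eta$ lies in the Cameron–Martin space. Hence
$$F_x=Z_x\eta+F_x^\perp,$$
where under $\mathbb P$ the variable $Z_x$ is centered Gaussian, of variance $\sigma^2>0$, and independent of $F_x^\perp$.

We have $\eta(0)=\eta''(0)=0$, $\eta'(0)=-1$, and $\eta\ge0$ on $(-\infty,0]$. Thus increasing $Z_x$ preserves $\mathcal R$, raises $H_{xx}$ at unit rate and does not change $F_x''(0)$. In particular, *the density in (6) is nondecreasing in each $Z_x$.*

Let $\mathcal F_J$ be the $\sigma$-field generated by all the $F_y^\perp$ and by the $Z_y$ with $y\notin J$. Set
$$W_x=(1+Z_x^+)^3,\qquad\pi_x(\varepsilon)=\varepsilon^{-2}\,\mathbb Q(\xi_x\le\varepsilon\mid\mathcal F_x).$$

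**Lemma 11.** *(i) There is a bounded probability density $\varrho$, depending only on $\sigma$, such that the conditional $\mathbb Q$-density of $(Z_x)_{x\in J}$ given $\mathcal F_J$ is at most $\prod_{x\in J}CW_x\varrho(Z_x)$.*

*(ii) There is an $\mathcal F_x$-measurable $M_x$, with $1\le M_x\le1+Z_x^+$, such that*
$$\pi_x(\varepsilon)\le CM_x^2,\qquad\pi_x(\varepsilon')\le\pi_x(\varepsilon)+CM_x^3\varepsilon\qquad\text{for all }0<\varepsilon'\le\varepsilon. \tag{14}$$

*Proof.* (i) Let $p$ be the $\mathbb P$-density of $Z_x$. The conditional density is proportional to $V(z)\prod p(z_x)$, with $V$ nondecreasing. For every $z$, the normalizing constant is therefore at least $V(z)\prod\int_{z_x}^\infty p$. So the density is at most the product of the hazard rates $p(z_x)/\int_{z_x}^\infty p$. The hazard rate is at most $C(1+z)$ for $z\ge0$ and at most $2p(z)$ for $z\le0$. Its quotient by $(1+z^+)^3$ is thus bounded and integrable.

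(ii) We have $\xi_x=Z_x-z_*$, with $z_*$ measurable for $\mathcal F_x$. Set $M=M_x=1+z_*^+$. Since $\det H=\xi_x\det H_{\Lambda\setminus x}$, the conditional density of $\xi_x$ on $(0,\infty)$ is $tk(t)$, where $k(t)/p(t+z_*)$ is nondecreasing. It follows that
$$k(t)\ge k(s)\,e^{-(t-s)M/\sigma^2}\qquad\text{for }0<s\le t\le1 .$$
Integrating $tk(t)$ over $[1/2M,1/M]$ gives $k(s)\le CM^2$ for $s\le1/2M$. As $\pi_x(\varepsilon)=\int_0^1tk(\varepsilon t)\,dt$, the first bound follows for $\varepsilon\le1/2M$. For larger $\varepsilon$ it is trivial.

For $\varepsilon'\le\varepsilon\le1$, the displayed inequality gives $\pi_x(\varepsilon)\ge(1-\varepsilon M/\sigma^2)\pi_x(\varepsilon')$. Together with the first bound, this proves the second. For $\varepsilon>1$ the first bound suffices. ∎

## 4 Proof of Theorem 4

We prove a fractional moment bound that also covers small positive energies. Write $R^D=(H_D-E)^{-1}$.

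**Proposition 12.** *There is $\lambda_0>0$ such that, for all $0\le E\le\lambda_0$, $D\subset\Lambda$ and $x,y\in D$,*
$$\mathbb Q\big[|R^D_{xy}|^{1/16}\big]\le Ce^{-c|x-y|}.$$

*Proof.* Let $r\ge2$ be an integer. Until $r$ is fixed, constants do not depend on it.

*Step 1: an a priori bound.* Let $n\ge1$ and $k\le n+1$. Consider a product
$$\Pi=\prod_{i=1}^k\big|(H_{D_i}-E_i)^{-1}_{p_iq_i}\big|,\qquad p_i,q_i\in D_i\setminus\bigcup_{j>i}D_j,$$
such that the set $J$ of all the $p_i,q_i$ lies on a walk of length $24nr$. We claim that
$$\mathbb Q[\Pi^{1/4}]\le r^{Cn}. \tag{15}$$

By Lemma 11(i), in estimating $\mathbb Q[\Pi^{1/2}/\prod_JW_y]$ we may take the $Z_y$, $y\in J$, independent with density $\varrho$, at a cost $C^k$. Only the first factor of $\Pi$ depends on $Z_{p_1}$ and $Z_{q_1}$. We integrate these by Lemma 8 and continue in order, which gives
$$\mathbb Q\Big[\Pi^{1/2}\Big/\prod_JW_y\Big]\le C^k .$$
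The special case of Lemma 10 with $g=W^4$, together with (11), gives $\mathbb Q[\prod_JW_y]\le r^{Cn}$. The Cauchy–Schwarz inequality proves (15).

*Step 2: expansion.* We use the depleted resolvent expansion of [2]. Let $n=\lfloor|x-y|/(r+2)\rfloor$ and suppose that $n\ge1$. Starting from $D_1=D$ and $x_1=x$, put
$$B_i=D_i\cap B(x_i,r),\qquad D_{i+1}=D_i\setminus B(x_i,r+1).$$
If $y\in D_{i+1}$, two applications of the resolvent identity give
$$R^{D_i}_{x_iy}=\sum R^{B_i}_{x_iz_i}\,R^{D_i}_{p_iq_i}\,R^{D_{i+1}}_{x_{i+1}y}.$$
The sum is over edges $z_ip_i$ from $B_i$ to $D_i\setminus B_i$, and edges $q_ix_{i+1}$ from $D_i\setminus D_{i+1}$ to $D_{i+1}$. The points $z_i,p_i,q_i,x_{i+1}$ are at distances $r,r+1,r+1,r+2$ from $x_i$. Hence we can iterate $n$ times, and the sets $B_i$ are at mutual distance at least $2$.

Now substitute $R^{B_i}=G^{B_i}+E\,G^{B_i}R^{B_i}$. This bounds $|R^D_{xy}|$ by a sum of at most $r^{Cn}$ terms $E^{n-|I|}\Pi_0\Pi_1\Pi_2\Pi_3$, where $I\subset\{1,\dots,n\}$, $v_i\in B_i$, and
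$$\Pi_0=\prod_{i\in I}G^{B_i}_{x_iz_i},\qquad\Pi_1=\prod_{i\notin I}G^{B_i}_{x_iv_i},\qquad\Pi_2=\prod_{i\notin I}|R^{B_i}_{v_iz_i}|,\qquad\Pi_3=\Big(\prod_{i\le n}|R^{D_i}_{p_iq_i}|\Big)|R^{D_{n+1}}_{x_{n+1}y}| .$$
All the sites appearing as indices lie on a walk of length $12n(r+2)\le24nr$. So (15) applies to $\Pi_1$, $\Pi_2$ and $\Pi_3$.

*Step 3: the small factor.* Let $I\neq\emptyset$. By (8) and (12),
$$\Pi_0=\sum_{(\gamma_i)_{i\in I}}\det\big(G^{\cup_IB_i}\big)_{\cup\gamma_i},$$
where $\gamma_i$ runs over the self-avoiding paths from $x_i$ to $z_i$ in $B_i$. Each has more than $r$ vertices. By (10), Lemma 10 applies with $g=1$ and $\varepsilon\le\theta^{r|I|}\omega(\{x_i\}_{i\in I})$. With (11) we get
$$\mathbb Q[\Pi_0^{1/4}]\le r^{Cn}\theta^{r|I|/4},$$
which also holds for $I=\emptyset$.

For $E\le\theta^r$, the subadditivity of $t^{1/16}$ and Hölder's inequality now give
$$\mathbb Q\big[|R^D_{xy}|^{1/16}\big]\le\big(r^C\theta^{r/16}\big)^n .$$
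Fix $r$ so that $r^C\theta^{r/16}\le1/2$, and set $\lambda_0=\theta^r$. The remaining case $|x-y|<r+2$ follows from (15) with $n=k=1$. ∎

*Proof of Theorem 4.* By (7), (13) and (14), $\mathbb Q(G_{xx}\ge t)\le Ct^{-2}$. Since $G_{xy}^2\le G_{xx}G_{yy}$, we get $\mathbb Q[G_{xy}^{7/4}]\le C$. Interpolation with Proposition 12 at $E=0$ gives $\mathbb Q[G_{xy}^{3/2}]\le Ce^{-c|x-y|}$, which implies the first claim. As $\phi^x_y\le H_{xx}G_{xy}$, Hölder's inequality also gives
$$\mathbb Q[\phi^x_y]\le Ce^{-c|x-y|}. \tag{16}$$

Let $p_{xy}=\min(1,\phi^x_y)$, which is $\mathcal F_x$-measurable. By (16), all its moments decay exponentially in $|x-y|$. If $G_{xx}\ge G_{yy}$, then $\phi^x_y\le1$ and $G_{xy}=p_{xy}/\xi_x$. Otherwise $G_{xy}=p_{yx}/\xi_y$. By (14),
$$\mathbb Q(G_{xy}\ge t)\le Ct^{-2}\,\mathbb Q\big[M_x^2p_{xy}^2+M_y^2p_{yx}^2\big]\le Ct^{-2}e^{-c|x-y|}.\qquad∎$$

## 5 Proof of Theorem 2

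By (16), there is $c_1>0$ such that $U_x=\sum_ye^{c_1|x-y|}\phi^x_y$ satisfies $\mathbb Q[U_x]\le C$. Define also
$$\beta_x=\Big(\sum_y\phi^x_y\Big)\sum_yF_y''(0)(\phi^x_y)^3,\qquad Y_x=(1+2|\beta_x|)\,1\{\max_y\phi^x_y<2\}.$$
These variables are $\mathcal F_x$-measurable. Where $Y_x\ne0$ we have $\phi^x_y\le2p_{xy}$, so all moments of $Y_x$ are uniformly bounded. Along the driven interface, we evaluate these variables at $\tau_{u(f)}F$.

*Step 1: the upper bounds.* By Lemma 7(iii), the set $O=\{f:H(f)>0\}$ is open. By Theorem 3 and Fubini's theorem, it almost surely has full measure.

Let $f_0\in(0,1]$ be the right endpoint of a component of $O$. By Lemma 7(i), $u(f)\to u(f_0)$ as $f\uparrow f_0$, so $\xi_x\to0$ and $\phi^x\to\psi/\psi_x$. On $O$ we have $du/df=G\mathbf 1$. The variational definition of $\xi_x$ and (7) give
$$\frac{d\xi_x^2}{df}=-2\sum_yF_y''(u_y)(\phi^x_y)^2\,\xi_x(G\mathbf 1)_y\ \longrightarrow\ -2\beta_x(f_0)\qquad\text{as }f\uparrow f_0 .$$

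Suppose that $x$ maximizes $\psi$ and that $U_x(f_0)>K$, where $K\geq 0$. Put $b=\frac12+2|\beta_x(f_0)|$. For small $\varepsilon$, on the interval $(f_0-\varepsilon^2/b,f_0)$ we have $\xi_x\le\varepsilon$, $Y_x\ge b$ and $U_x>K$. Distinct endpoints give disjoint intervals. So the number of such endpoints is at most
$$\liminf_{\varepsilon\to0}\ \varepsilon^{-2}\int_0^1Y_x\,1\{\xi_x\le\varepsilon,\ U_x>K\}\,df .$$
By Fatou's lemma, Theorem 3 and (14), its expectation $\nu_x(K)$ satisfies
$$\nu_x(K)\le\liminf_{\varepsilon\to0}\mathbb Q[Y_x\pi_x(\varepsilon);U_x>K]\le C\,\mathbb Q(U_x>K)^{1/2}. \tag{17}$$

Take $K=0$ and sum over $x$. By stationarity, the right endpoints are locally finite. Since $O$ has full measure, they are exactly the instabilities. This proves the upper bound in (i). Since $\mathbb Q(U_x>K)\le C/K$, (17) also proves (ii).

*Step 2: the rate is linear in the direction of driving.* Let $\Sigma=\{h\in\mathbb R^\Lambda:\det H(h)=0\}$. For $e\ge0$, $e\neq0$, set
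$$\nu(e)=\mathbb E\,\#\{t\in(0,1]:h+te\in\Sigma\},$$
which does not depend on $h$. We claim that $\nu(\mathbf 1)=\sum_x\nu(e_x)$.

Regard $\xi_0$ as a function of the configuration $v$, on the open set where the Hessian at $v$ restricted to $\Lambda\setminus0$ is positive definite. Then $\partial\xi_0/\partial v_0=-F_0''(v_0)$. By Rice's formula, the zeros of $F_0''$ are almost surely locally finite. So $\{\xi_0=0\}$ is covered by countably many $C^1$ hypersurfaces.

This set contains $u(\Sigma)$, so $\Sigma=\Psi(u(\Sigma))$ is countably $(L^d-1)$-rectifiable. Let $\mathcal H$ be the Hausdorff measure of that dimension. At $\mathcal H$-almost every $h\in\Sigma$, the tangent space is the range of $H(h)$, and so the unit normal is $\psi(h)$.

Let $q$ be a probability density on $\mathbb R^\Lambda$. Apply the area formula [10, §3.2] to the map $(h,t)\mapsto h-te$ on $\Sigma\times(0,1]$. Using stationarity, we find
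$$\nu(e)=\int_0^1\mathbb E\int_\Sigma q(h-te)\,|\psi(h)\cdot e|\,d\mathcal H(h)\,dt=\mathbb E\int_\Sigma q\,|\psi\cdot e|\,d\mathcal H .$$
Since $\psi>0$, the last expression is additive in $e\ge0$, and the claim follows.

*Step 3: pushing one site.* For a path $F_x$, define
$$s_*=\inf\{s\ge0:F_x'(s)\ge a\},\qquad \mathcal T(F_x)=\int_0^{s_*}(a-F_x'(s))\,ds .$$
By ergodicity, $\mathcal T$ is finite $\mathbb P$-almost surely. By (13), there is an integer $T$, depending only on $d$ and $S$, with $\mathbb Q(\mathcal T(F_x)\ge T)\le1/2$.

Suppose that $H(te_x)>0$ for all $t\in[0,T]$. Then $t\mapsto u_x(te_x)$ is $C^1$ and increasing, $F_x'<a$ on its range, and
$$1=\xi_x\frac{du_x}{dt}\le\big(a-F_x'(u_x)\big)\frac{du_x}{dt}.$$
Integration gives $T\le\mathcal T\big(F_x(u_x(0)+\cdot)\big)$, an event of probability at most $1/2$. Hence $T\nu(e_x)\ge1/2$. Step 2 gives $\nu(\mathbf 1)\ge L^d/2T$, which completes the proof. ∎

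Since $\nu(\mathbf 1)\le L^d\nu_x(0)$, inequality (17) also shows that
$$\liminf_{\varepsilon\to0}\mathbb Q[Y_x\pi_x(\varepsilon)]\ge c. \tag{18}$$

## 6 Proof of Theorem 1

Write $N=N_{L,m}$. Let $P$ be the spectral projection of $H$ on $[0,\lambda]$ and let $\mu_x=\|Pe_x\|^2$, so that $N(\lambda)=\mathbb Q[\mu_x]$.

*Step 1: the upper bound.* Let $\chi=G\mathbf 1$ be the landscape function (see [4]). Since $H\chi=\mathbf 1$,
$$v\cdot Hv=\sum_x\frac{v_x^2}{\chi_x}+\sum_{\{x,y\}:\,x\sim y}\chi_x\chi_y\Big(\frac{v_x}{\chi_x}-\frac{v_y}{\chi_y}\Big)^2 .$$
Thus $H\ge\operatorname{diag}(1/\chi_x)$, and the min–max principle gives $N(\lambda)\le\mathbb Q(\chi_x\ge1/\lambda)$.

Apply Theorem 4 with thresholds proportional to $te^{-c|x-y|/4}$ and of sum at most $t$. This gives
$$\mathbb Q\Big(\sum_{y:\,|y-x|\ge\ell}G_{xy}\ge t\Big)\le Ce^{-c\ell}t^{-2}\qquad\text{for }\ell\ge0. \tag{19}$$
The case $\ell=0$ proves $N(\lambda)\le C\lambda^2$.

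*Step 2: the low modes are carried by soft sites.* We show that for $0<\delta\le1/2$ there is $T_\delta$, independent of $L$, $m$ and $\lambda$, such that
$$\mathbb Q[\mu_x;\ \xi_x>T_\delta\lambda]\le C\delta\lambda^2. \tag{20}$$

First, $\sum_x\mu_x/\chi_x\le\operatorname{tr}(PH)\le\lambda\operatorname{tr}P$. Therefore
$$\mathbb Q[\mu_x;\ \chi_x\le\delta/\lambda]\le\delta N(\lambda)\le C\delta\lambda^2 .$$
Next, by (19) and Theorem 4, we can choose $\ell$ and then $b$, depending on $\delta$, so that
$$\sum_{|y-x|>\ell}G_{xy}\le\frac\delta{2\lambda},\qquad\max_{|y-x|\le\ell}G_{yy}\le\frac b\lambda$$
outside an event of probability $2\delta\lambda^2$. If these bounds hold and $\chi_x>\delta/\lambda$, then $G_{xy}^2\le G_{yy}/\xi_x$ gives
$$\frac{\delta}{2\lambda}\le(2\ell+1)^d\Big(\frac b{\lambda\xi_x}\Big)^{1/2}.$$
This means that $\xi_x\le T_\delta\lambda$, with $T_\delta=4b(2\ell+1)^{2d}/\delta^2$. As $\mu_x\le1$, (20) follows.

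*Step 3: reduction to the effective stiffness.* Fix $x$ and drop it from the notation. For $K\ge1$, let
$$n=\|\phi\|^2\ge1,\qquad\Omega_K=\{n\le K,\ \|G^{\Lambda\setminus x}\phi\|\le K\}\in\mathcal F_x .$$
We have $\sqrt n\le U$ and $\|G^{\Lambda\setminus x}\phi\|^{1/2}\le\sum_y(\phi_y\chi_y)^{1/2}$. Both right sides have bounded mean, by (16) and Theorem 4. Hence $\mathbb Q(\Omega_K^c)\le CK^{-1/2}$.

Define
$$\Theta_K(\lambda)=\lambda^{-2}\,\mathbb Q[n^{-1};\ \Omega_K,\ \xi\le\lambda n]=\mathbb Q[n\,\pi(\lambda n);\ \Omega_K].$$
By (14), this function is almost monotone:
$$\Theta_K(\lambda')\le\Theta_K(\lambda)+CK^2\lambda\qquad\text{for }\lambda'\le\lambda. \tag{21}$$

On $\Omega_K$, formula (7) gives
$$\|G(e_x-\phi/n)\|\le K,\qquad\|(G-n/\xi)\phi\|\le K .$$
The first bound implies $\|P(e_x-\phi/n)\|\le K\lambda$. By the second bound and the spectral theorem,

- if $\xi\le(1-\delta)\lambda n$, then $\|(1-P)\phi\|\le K\lambda/\delta$;
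- if $\xi>(1+\delta)\lambda n$, then $\|P\phi\|\le2K\lambda/\delta$.

So on $\Omega_K$, for $\lambda\le\delta/K$,
$$\Big(\frac1n-\frac{9K\lambda}\delta\Big)1\{\xi\le(1-\delta)\lambda n\}\ \le\ \mu\ \le\ \frac1n1\{\xi\le(1+\delta)\lambda n\}+\frac{9K\lambda}\delta .$$
Since $\mathbb Q(\xi\le K\lambda)\le CK^2\lambda^2$, the left inequality gives
$$\lambda^{-2}N(\lambda)\ge(1-\delta)^2\,\Theta_K\big((1-\delta)\lambda\big)-C_{K,\delta}\lambda. \tag{22}$$

We use the right inequality on $\Omega_K\cap\{\xi\le T_\delta\lambda\}$, an event of probability at most $CT_\delta^2\lambda^2$. By (14),
$$\mathbb Q(\Omega_K^c,\ \xi\le T_\delta\lambda)\le CT_\delta^2K^{-1/4}\lambda^2,$$
which is at most $\delta\lambda^2$ for a suitable $K=K_\delta$. With (20), we obtain
$$\lambda^{-2}N(\lambda)\le(1+\delta)^2\,\Theta_{K_\delta}\big((1+\delta)\lambda\big)+C\delta+C_\delta\lambda. \tag{23}$$

*Step 4: the lower bound.* By (14), the event $\Omega_K^c\cup\{Y>K\}$ contributes at most $CK^{-1/4}$ to the expectation in (18). So there are $K$ and $c_2>0$, depending only on $d$ and $S$, with
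$$\liminf_{\varepsilon\to0}\mathbb Q[\pi(\varepsilon);\Omega_K]\ge c_2 .$$
This limit is taken at fixed $L$ and $m$, but (14) makes it uniform. Indeed, for $\varepsilon\le\lambda$,
$$\Theta_K(\lambda)\ge\mathbb Q[\pi(\lambda n);\Omega_K]\ge\mathbb Q[\pi(\varepsilon);\Omega_K]-CK\lambda .$$
Hence $\Theta_K(\lambda)\ge c_2-CK\lambda$. By (22) with $\delta=1/2$, we get $N(\lambda)\ge c\lambda^2$ for $\lambda\le c$. Since $N$ is nondecreasing, the bound extends to $\lambda\le1$ with a smaller constant.

*Step 5: the asymptotics.* Let $\lambda'\le\lambda/3$, so that $(1+\delta)\lambda'\le(1-\delta)\lambda$. Combine (23) at $\lambda'$ with (21), with (22) at $\lambda$, and with Step 1. For $\lambda\le\delta/K_\delta$ this gives
$$\frac{N(\lambda')}{\lambda'^2}\le\frac{N(\lambda)}{\lambda^2}+C\delta+C_\delta\lambda ,$$
uniformly in $L$ and $m$. The inequality passes to any weak limit, first at continuity points and then, by right continuity, for all $\lambda'<\lambda/3$ with $\lambda<\delta/K_\delta$.

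For such a limit, take the upper limit as $\lambda'\to0$, then the lower limit as $\lambda\to0$, and finally let $\delta\to0$. This shows that $N(\lambda)/\lambda^2$ converges. By Steps 1 and 4, the limit is finite and positive. ∎

## 7 Proof of the complementary results

*Proof of Theorem 5.* We adapt the usual spectral averaging argument [3, Chapter 7]. We may assume that $x\neq y$. Let $s=1/16$ and
$$T_{xy}=\sum_{0\le\lambda_j\le\lambda_0}|\psi_j(x)|^{2-s}|\psi_j(y)|^s\le1 .$$
The sum in the theorem is at most $(T_{xy}T_{yx})^{1/2}$, so it suffices to bound $\mathbb Q[T_{xy}]$.

Fix all entries of $H$ except $t=H_{xx}$. A given $E$ has an eigenvector with $\psi(x)\neq0$ for at most one value of $t$. We may therefore ignore the eigenvalues of $H_{\Lambda\setminus x}$ when integrating in $t$.

With $b=\sum_{z\sim x}e_z$, any other $E$ is an eigenvalue of $H$ exactly when $t=E+b\cdot R^{\Lambda\setminus x}b$. The eigenvector is then proportional to $e_x+R^{\Lambda\setminus x}b$, and $dt/dE=\psi(x)^{-2}$. Consequently
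$$\int_{\mathbb R}T_{xy}\,dt=\int_0^{\lambda_0}\big|(R^{\Lambda\setminus x}b)_y\big|^s\,dE .$$
Lemma 11(i) and Proposition 12 now give $\mathbb Q[T_{xy}/W_x]\le Ce^{-c|x-y|}$. Finally, since $T_{xy}\le T_{xy}^{1/2}$,
$$\mathbb Q[T_{xy}]\le\mathbb Q[T_{xy}/W_x]^{1/2}\,\mathbb Q[W_x]^{1/2}\le Ce^{-c|x-y|}.\qquad∎$$
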